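\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\qand}{\quad\text{and}\quad}
\def\inte{\operatorname{int}}
\def\dist{\operatorname{dist}}
\def\tr{\operatorname{tr}}
\def\id{\operatorname{id}}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\begin{document}
\title[Infinitely many two-dimensional attractors]{Persistent tangencies and infinitely many two-dimensional attractors in two-parameter families}
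\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study analytic two-parameter families of three-dimensional diffeomorphisms unfolding a homoclinic tangency of a dissipative saddle-focus with two expanding directions. We prove that every nondegenerate such family has open sets of parameters in which these tangencies are dense, and in which the generic map has infinitely many attractors with two positive Lyapunov exponents. For families of planar maps, the generic map in the corresponding open sets is moreover universal: its rescaled iterates approximate every composition of diffeomorphisms and folds. The results apply to three-dimensional H\'enon maps, to generalized homoclinic tangencies and to their limit return maps $(x,y)\mapsto(a+y^2,x+by)$. In the last case the open sets fill whole sectors at $(-2,0)$ and accumulate on the parameter conjugate to the two-dimensional tent map.
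\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of our understanding of non-hyperbolic dynamics rests on one observation: near a homoclinic tangency of a dissipative surface diffeomorphism, return maps look like quadratic maps of the interval. In families unfolding such a tangency, Newhouse and Robinson \cite{N79,R83} found intervals of parameters where the generic map has infinitely many sinks, and Mora and Viana \cite{MV93}, extending \cite{BC91}, found strange attractors with one positive Lyapunov exponent. Colli \cite{C98} obtained infinitely many coexisting strange attractors by perturbing in the space of all diffeomorphisms.

When the unstable manifold has dimension two, the quadratic maps of the interval give way to the planar family
$$T_{a,b}(x,y)=(a+y^2,\,x+by);$$
see Tatjer \cite{T01} and also \cite{GST08}. Pumari\~no and Tatjer showed that $T_{-4,-2}$ is conjugate on an invariant triangle to a two-dimensional tent map \cite{PT06}, and numerically found many parameters with two positive exponents \cite{PT07}. This started a programme whose goal is to prove the persistence and the coexistence of two-dimensional attractors in these bifurcations; see \cite{PRTV14,PRV17,MPRV22}. It has been carried out for piecewise linear models. In particular, two-dimensional tent maps with large slope have a unique absolutely continuous invariant probability measure, which varies continuously \cite{APV17}, as does its entropy \cite{AP21}.

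Here we deal with the smooth families themselves, and prove a theorem of Newhouse--Robinson type for two-dimensional attractors. Such attractors are easier to produce if one is free to perturb the system. Robust examples go back to Viana \cite{V97}, and arbitrary perturbations of tangencies and cycles are known to lead to universal dynamics \cite{BD03,GTS07,Tu15,MT26}. Those arguments use an unbounded number of parameters. In the present work the family is given in advance, and only its two parameters may be moved.

The proofs have three main ingredients. The first is a blender-like construction which makes tangencies dense in an explicit open set of parameters. The second is a rescaling which doubles the number of effective parameters, and which can be repeated indefinitely. The third is a lower bound for the second Lyapunov exponent of strongly dissipative analytic maps, in a situation where neither an invariant cone nor a bunching condition is available for it.

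\subsection{Focal tangencies}\label{se.focal}
Let $(f_t)$ be a real analytic family, with $t$ in an open subset of $\R^2$. Its members are either diffeomorphisms of $\R^3$ (or of a closed three-manifold) or maps of $\R^2$. To treat both cases together, we identify a planar map $f$ with $(w,z)\mapsto(f(w),0)$.

Let $p$ be a fixed point of $f_{t_0}$, or of an iterate, which then replaces $f_{t_0}$ in this definition. Assume that its eigenvalues are $\lambda e^{\pm i\vartheta}$ and $\nu$, with
$$\lambda>1,\qquad 0<\vartheta<\pi\qand |\nu|\lambda^2<1.$$
Take coordinates $(w,z)\in\R^2\times\R$, depending on $t$, in which $W^u_{loc}(p)=\{z=0\}$ and $W^s_{loc}(p)=\{w=0\}$. We say that $f_{t_0}$ has a \emph{focal tangency} if there are $q=(w_0,0)$ and $k\ge1$ such that, writing $f_t^k=(W_t,Z_t)$ near $q$,
\begin{itemize}
\item[(F$_1$)] $W_{t_0}(q)=0$, and $w\mapsto W_{t_0}(w,0)$ has a Whitney fold at $w_0$.
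\end{itemize}
For diffeomorphisms this is just a quadratic homoclinic tangency of a saddle-focus. Let $\mu(t)$ be the signed distance from $0$ to the curve of critical values of $W_t(\cdot,0)$. The tangency is \emph{nondegenerate} if
\begin{itemize}
\item[(F$_2$)] $d\mu$ and $d\vartheta$ are linearly independent at $t_0$.
\end{itemize}
We denote by $\cT$ the set of parameters with a nondegenerate focal tangency, and call
$$\cN=\inte\overline{\cT}$$
the \emph{Newhouse set} of the family.

\begin{maintheorem}\label{th.persist}
Every point of $\cT$ belongs to the closure of $\cN$.
\end{maintheorem}

\subsection{Two-dimensional attractors}
We say that a point has \emph{two positive exponents} if there is a tangent plane $E$ at that point with $\limsup\frac1n\log\|(Df^n|E)^{-1}\|<0$. Consider a solid torus (an annulus, in the planar case) which is mapped into its interior by an iterate of $f$. We call its orbit an \emph{expanding trap} if Lebesgue almost every point in it has two positive exponents and lies in the basin of a Sinai-Ruelle-Bowen (SRB) measure with two positive exponents. In the planar case we require these measures to be absolutely continuous.

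\begin{maintheorem}\label{th.attr}
For every $n$, the parameters $t$ for which $f_t$ has $n$ pairwise disjoint expanding traps contain an open and dense subset of $\cN$. In particular, for $t$ in a residual subset of $\cN$, the map $f_t$ has infinitely many physical SRB measures with two positive Lyapunov exponents.
\end{maintheorem}

The positivity of the exponents is proved in Section~\ref{se.lyap}. To pass from exponents to measures we quote \cite{ABV00} in the plane, and the preprint \cite{BB25} of Ben Ovadia and Burguet in dimension three.

\subsection{Universal maps}
We endow $C^\infty(\R^2,\R^2)$ with the topology of uniform convergence of all derivatives on compact sets. Let $\cS$ be the closure of the semigroup generated by all diffeomorphisms of the plane and the fold $(u,v)\mapsto(u^2,v)$. A \emph{renormalization} of a planar map $f$ is a map $\psi^{-1}\circ f^n\circ\psi$, where $n\ge1$ and $\psi$ is a diffeomorphism. Adapting a notion from \cite{BD03,Tu15}, we say that $f$ is \emph{universal} if the closure of its renormalizations contains $\cS$. Nothing more can be asked of $T_{a,b}$, since all its renormalizations lie in~$\cS$.

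\begin{maintheorem}\label{th.univ}
For a family of planar maps, $f_t$ is universal for $t$ in a residual subset of $\cN$.
\end{maintheorem}

Thus these maps also have infinitely many sinks, attracting invariant circles and Plykin attractors.

\subsection{Quadratic maps}
In the coordinates $(u,v)=(y,x+by)$ the map $T_{a,b}$ becomes
$$M_{a,b}(u,v)=(v,\,u^2+a+bv).$$
Near $(-2,0)$, in the sector $4|b|\le a+2$, it leaves invariant the square $[-R,R]^2$ with $R=-a/(1-|b|)$. There its second iterate is a pair of weakly coupled chaotic quadratic maps, and one might expect a single large attractor, as for the tent maps. In fact, the Newhouse set has full density in this sector at its vertex.

\begin{maintheorem}\label{th.mira}
For each $\kappa>0$ there is $\epsilon>0$ such that the Newhouse set $\cN$ of the family $T_{a,b}$ contains
$$\Sigma_\kappa=\left\{(a,b):\ \kappa(a+2)<|b|<(a+2)/4<\epsilon\right\}.$$
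Moreover, $(-4,-2)$ belongs to the closure of $\cN$.
\end{maintheorem}

In particular, periodic windows are dense in $\Sigma_\kappa$, in agreement with the conjecture of \cite{BHGY97} for two parameters and two positive exponents. Also, the uniqueness of the measure and the continuity of its entropy do not pass from the tent maps to the family $T_{a,b}$; see Remark~\ref{re.tent}.

Finally, consider the three-dimensional H\'enon maps
$$H_{a,b,B}(u,v,z)=(v,\,u^2+a+bv+Bz,\,u),$$
which are diffeomorphisms for $B\neq0$. Maps of this kind are the standard numerical examples of hyperchaos \cite{BK90}.

\begin{maintheorem}\label{th.henon}
Let $\Delta\subset\Sigma_\kappa$ be a compact disc. Assume that an iterate of $(f_t)$ is, after $C^4$ changes of parameters and coordinates, sufficiently $C^4$-close to the family $(H_{a,b,0})_{(a,b)\in\Delta}$ on a sufficiently large box. Then the Newhouse set of $(f_t)$ contains the parameters corresponding to $\inte\Delta$.
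\end{maintheorem}

So, for every sufficiently small $B\ne0$ and generic $(a,b)\in\Delta$, the map $H_{a,b,B}$ has infinitely many physical SRB measures with two positive exponents. The same conclusion holds on open sets of parameters in the analytic unfoldings of generalized homoclinic tangencies with two-dimensional unstable manifold studied in \cite{T01}. Indeed, under the assumption of smooth linearizability made there, Tatjer proved that their rescaled return maps converge smoothly to $H_{a,b,0}$.

Let us also say what is not proved. The traps we find have large periods, and in dimension three we make no claim about the transitivity of their maximal invariant sets. Our results do not decide whether $T_{a,b}$ has a \emph{large} two-dimensional attractor for a nowhere dense set of parameters with positive measure.

Sections~\ref{se.univ} to~\ref{se.persist} contain the ingredients of the proofs, which are put together in Section~\ref{se.proofs}. The letters $c,C$ denote positive constants that may change from line to line.

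\section{Doubling of parameters}\label{se.univ}
In this section we prove the following result.

\begin{proposition}\label{pr.univ}
Every element of $\cS$ is a limit of affine conjugates of iterates of maps $M_{a,b}$.
\end{proposition}

Let $\cM_m$ be the set of compositions of $m$ maps $M_{a_j,b_j}$. Let $\mathcal R_m$ be the closure of the set of affine conjugates of iterates of elements of $\cM_m$. It is invariant under affine conjugation and under iteration. The main step is to show that $\cM_{2m}\subset\mathcal R_m$. Renormalizations leading to compositions of two H\'enon-like maps appear in \cite{Be18}. The point here is that the choice of combinatorics supplies as many new parameters as there were old ones.

\subsection{Cycles with many folds}
Put $\varpi_0=1$ and $\varpi_i=-4^{-i}$ for $i\ge1$. Let $\D$ be the dense set of those $\theta\in\R$ such that $2^i\theta\equiv\pm2\pi/3\pmod{2\pi}$ for some $i\ge0$. Given angles $(\theta_j)_{j\in\Z/2m}$, define a linear map $\Xi:\R^{2m}\to\R^{2m}$ of the variables $(\alpha_n,\beta_n)_{n\in\Z/m}$ by
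$$\Xi_j(\alpha,\beta)=\sum_{i\ge0}\varpi_i\left(\alpha_{j+2i}+2\beta_{j+2i}\cos2^i\theta_j\right),\qquad j\in\Z/2m.$$

\begin{lemma}\label{le.cycle}
Let $\omega_j\in\D$ be positive numbers with $\omega_{j-1}\equiv\theta_j\pmod{2\pi}$ for $j\in\Z/2m$. Assume that $\Xi$ is invertible, and define $(\alpha^*,\beta^*)$ and $\Gamma_j$ by
$$\Xi_j(\alpha^*,\beta^*)=\omega_j^2\qand\Gamma_j=-\frac1{\omega_{j-1}}\sum_{i\ge0}2^i\varpi_i\,\beta^*_{j+2i}\sin2^i\theta_j.$$
Given real numbers $s_j$, let $N_j(u,v)=(v,\,\omega_{j-2}^{-2}u^2+s_j+\Gamma_jv)$. Then $N_{2m-1}\circ\dots\circ N_0\in\mathcal R_m$.
\end{lemma}

\begin{proof}
Let $k$ be a large multiple of $m$ and $\ell=2k+1$. Orbits of elements of $\cM_m$ correspond to solutions of
\begin{equation}\label{eq.rec}
y_{n+2}=y_n^2-2+4^{-k}(\alpha_n+\beta_ny_{n+1}).
\end{equation}
We take $(\alpha,\beta)$ in a fixed ball around $(\alpha^*,\beta^*)$. Write $y^j_i=y_{j\ell+2i}$ for $0\le i\le\ell$, so that $y^j_\ell=y^{j+2}_0$. The coefficients at time $j\ell+2i$ have index $j+2i$ modulo $m$, and the term that follows $y^j_i$ in the sequence is
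$$\tilde y^j_i=y^{j-1}_{k+1+i}\ \text{ if } i\le k,\qquad \tilde y^j_i=y^{j+1}_{i-k}\ \text{ if } i>k.$$

\emph{Step 1: orbits of the Chebyshev map.} We have $2^k\omega_j\equiv\pm2\pi/3$. With the corresponding sign, set
$$\phi^j_i=2^{i-k-1}\left(\omega_j\mp2^{-k}\pi/6\right),\qquad z^j_1=-2\cos\phi^j_1,\qquad z^j_i=2\cos\phi^j_i\quad(2\le i\le\ell).$$
Then $z^j_{i+1}=(z^j_i)^2-2$ and $z^j_\ell=0$. The angles $\phi^j_i$ are small for $i\le k-C$, and stay at a definite distance from $\frac\pi2\Z$ for $k-C<i<\ell$. Since $2\cos\phi=\sin2\phi/\sin\phi$, we get, uniformly in $k$,
\begin{equation}\label{eq.exp}
\prod_{r=i}^{i'-1}|2z^j_r|=2^{i'-i}\left|\frac{\sin\phi^j_{i'}}{\sin\phi^j_i}\right|\ge c\,2^{i'-i},\qquad1\le i\le i'\le\ell.
\end{equation}

\emph{Step 2: a periodic pseudo-orbit.} We look for a $2m\ell$-periodic sequence $\bar y$ which vanishes on $\ell\Z$ and satisfies \eqref{eq.rec} for $n\notin\ell\Z$. Write $\bar y^j_i=z^j_i+\zeta^j_i$ for $i\ge1$, and let $e^j_i$ be the value of $\alpha_n+\beta_n\bar y_{n+1}$ at $n=j\ell+2i$. The equations become
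$$\zeta^j_i=-\sum_{i'=i}^{\ell-1}\frac{(\zeta^j_{i'})^2+4^{-k}e^j_{i'}}{\prod_{r=i}^{i'}2z^j_r}.$$
By \eqref{eq.exp}, the right hand side is a contraction of a ball of radius $C4^{-k}$ in the supremum norm. So there is a solution $\zeta=O(4^{-k})$, continuous in $(\alpha,\beta)$. Its defect at time $j\ell$ is $E_j=-2+4^{-k}e^j_0-\bar y^j_1$. For fixed $i$ and $k\to\infty$ we have
$$e^j_i\to\alpha_{j+2i}+2\beta_{j+2i}\cos2^i\theta_j,\qquad\prod_{r=1}^i2z^j_r\to\frac1{\varpi_i},\qquad4^k(2+z^j_1)\to\omega_j^2.$$
Hence $4^kE_j\to\Xi_j(\alpha,\beta)-\omega_j^2$, uniformly in $(\alpha,\beta)$. Since $\Xi$ is invertible, Brouwer's theorem gives parameters, tending to $(\alpha^*,\beta^*)$, for which $E_j=64^{-k}s_j$ for all $j$. We fix them.

\emph{Step 3: rescaling.} For $1\le i\le\ell$ write $y^j_i=\bar y^j_i+\sigma^j_iY^j_i$, where $\sigma^j_i=64^{-k}\prod_{r=1}^{i-1}2\bar y^j_r$. Uniformly in $i\ge2$,
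$$\sigma^j_i=-(1+o(1))\,64^{-k}\,2^{k+i-1}\,\frac{\sin\phi^j_i}{\omega_j}.$$
So $64^k|\sigma^j_i|$ has order $4^i$ for $i\le k$ and order $2^{k+i}$ for $i>k$, and $8^k|\sigma^j_\ell|\to1/\omega_j$. Now \eqref{eq.rec} reads
\begin{align*}
Y^j_1&=\left(\omega_{j-2}^{-2}+o(1)\right)(Y^{j-2}_\ell)^2+s_j+c^j_0\,\tilde Y^j_0,\\
Y^j_{i+1}&=Y^j_i+O(8^{-k})(Y^j_i)^2+c^j_i\,\tilde Y^j_i,\qquad1\le i<\ell,
\end{align*}
where $c^j_i=4^{-k}\beta_{j+2i}\,\tilde\sigma^j_i/\sigma^j_{i+1}$ and tildes have the same meaning as above. The sizes of the $\sigma^j_i$ give $|c^j_i|\le C2^{-i}$ for $i\le k$, and $|c^j_i|\le C8^{-k}$ for $i>k$. For fixed $i$,
$$c^j_i\to-\omega_{j-1}^{-1}\,2^i\varpi_i\,\beta^*_{j+2i}\sin2^i\theta_j.$$
The state at time $j\ell$ has the affine coordinates $(u,v)=(Y^{j-2}_\ell,Y^{j-1}_{k+1})$. Take them in a bounded subset of $\C^2$. By induction on time up to $(j+1)\ell$, the numbers $Y^{j-1}_{k+1+i}$ equal $v+O(k8^{-k})$ and the numbers $Y^j_i$ remain bounded. Therefore the next state $(Y^{j-1}_\ell,Y^j_{k+1})$ converges uniformly to $N_j(u,v)$. As $2m\ell$ is a multiple of $m$, the lemma follows from Cauchy's estimates.
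\end{proof}

\begin{lemma}\label{le.double}
$\cM_{2m}\subset\mathcal R_m$.
\end{lemma}

\begin{proof}
Fix real numbers $\gamma_j$, $j\in\Z/2m$. The continuous function
$$\chi(\theta)=-\sum_{i\ge0}2^i\varpi_i\sin2^i\theta=-\sin\theta+\sum_{i\ge1}2^{-i}\sin2^i\theta$$
is odd about $0$ and about $\pi$. For $\tau=2^{-r}\pi$ with $r\ge3$, the last sum at $\tau$ and at $\pi+\tau$ is at least $2(r-1)\tau/\pi>\tau$, so $\chi$ is positive at both points. Thus, as $K\to\infty$, we can choose $\theta_j\in\D$ with $K\chi(\theta_j)\to\gamma_j$, in such a way that $\theta_j\to0$ for $0\le j<m$ and $\theta_j\to\pi$ for $m\le j<2m$.

The limit of $\Xi$ satisfies $\Xi_j-\Xi_{j+m}=4\beta_j$ for $0\le j<m$. On its kernel we therefore have $\beta=0$ and $\alpha_j=\sum_{i\ge1}4^{-i}\alpha_{j+2i}$, whence $\alpha=0$. So $\Xi^{-1}$ exists and is bounded for large $K$.

Let $R=K^2$, $\alpha^0_n=\frac32R^2$ and $\beta^0_n=KR$. Then $\Xi_j(\alpha^0,\beta^0)=R^2+O(KR)$. Choose $\omega_j\equiv\theta_{j+1}$ within $2\pi$ of the square root of this number. We get $\omega_j/R\to1$ and $\beta^*_n=KR+O(R)$. Since $\sum2^{-i}|\sin2^i\theta_j|\to0$, it follows that $\Gamma_j\to\gamma_j$. Apply Lemma~\ref{le.cycle} with $s_j=R^2a_j$ and conjugate by the homothety of ratio $R^2$. The maps $N_j$ then converge to $M_{a_j,\gamma_j}$.
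\end{proof}

\subsection{Folds and diffeomorphisms}
We now complete the proof of Proposition~\ref{pr.univ}. By Lemma~\ref{le.double} we have $\mathcal R_{2m}\subset\mathcal R_m$, and so $\cM_n\subset\mathcal R_1$ whenever $n$ is a power of two.

Consider the maps $(u,v)\mapsto(v,P(u)+bv)$ with $\deg P\le2$. A composition of $n$ of them, with leading coefficients $\kappa_j\ne0$, is affinely conjugate to an element of $\cM_n$. Indeed, one translates each variable of the recurrence to the critical point of the corresponding polynomial, and rescales it by an $n$-periodic factor with $\sigma_{j+2}=\kappa_j\sigma_j^2$. This determines the signs of the $\sigma_j$ and is an invertible linear system for $\log|\sigma_j|$. The maps $(v,u)$ and $(v,-u-v)$ have orders two and three, so any composition can be padded to have length a power of two. Hence $\mathcal R_1$ contains the closed semigroup $\mathcal Q$ generated by these maps. Since $\mathcal Q$ contains $(v,u)$ and $(P(u)+bv,v)$, it contains the fold and all affine maps.

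It remains to see that $\mathcal Q$ contains all diffeomorphisms. We follow the idea of Anders\'en and Lempert \cite{AL92}. Let $\mathfrak g$ be the set of vector fields of the form $\lim n(G_n-\id)$ with $G_n\in\mathcal Q$. This set is closed, stable under addition, and stable under push-forward by any diffeomorphism that lies in $\mathcal Q$ together with its inverse. It contains all multiples of $u^2\partial_u$ and all affine fields. By the convergence of Euler's method, the time-one map $\lim G_n^n$ of a complete field in $\mathfrak g$ lies in $\mathcal Q$.

The shear $(u,v+su^k)$ sends $u^2\partial_u$ to $u^2\partial_u+sku^{k+1}\partial_v$. By induction on the degree, $P(u)\partial_v\in\mathfrak g$ for every polynomial $P$. The shear $(u,v+P(u))$ sends $v^2\partial_v$ to $(v-P(u))^2\partial_v$, and so $P(u)v\partial_v\in\mathfrak g$ as well. Both facts hold in any linear coordinates. Now, every polynomial in two variables is a linear combination of powers of linear forms. So, subtracting fields of the second kind, we can make any polynomial field divergence free, and then its Hamiltonian shows that it is a sum of fields of the first kind. Thus $\mathfrak g$ contains all polynomial fields, hence all smooth ones. Finally, on any disc a diffeomorphism coincides with a linear map composed with the time-one map of a compactly supported time-dependent field. This proves the proposition.

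\section{A map of the annulus}\label{se.model}
Here we find in $\cS$ a skew product in the spirit of \cite{V97}. Let $\T=\R/2\pi\Z$ and $\iota(\theta,x)=e^{-x}(\cos\theta,\sin\theta)$. We call a smooth map $F$ of $\T\times\R$ \emph{realizable} if $\iota F\iota^{-1}$ can be $C^\infty$-approximated by elements of $\cS$ on every compact subset of $\R^2\setminus\{0\}$. Realizable maps form a closed semigroup.

\begin{proposition}\label{pr.model}
There are a smooth function $g:\T\times\R\to\R$ and a compact interval~$I$ such that
$$F_d(\theta,x)=(d\theta,\,g(d\theta,x))$$
is realizable for every $d=4^n$, $n\ge1$, and for all $x\in I$:
\begin{itemize}
\item[(G$_1$)] $g(\cdot,x)$ takes values in $\inte I$, and $|\partial^i_\theta g(\cdot,x)|\le1/2$ for $1\le i\le3$;
\item[(G$_2$)] $\partial_xg(\cdot,x)$ changes sign, and its zeros have order at most three;
\item[(G$_3$)] the mean of $\log|\partial_xg(\cdot,x)|$ over $\T$ is larger than $5$.
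\end{itemize}
\end{proposition}

\begin{proof}
By the Schoenflies theorem, an embedding into $\R^2$ of a compact essential annulus of $\T\times\R$, which sends the upper boundary to the inner one, has the form $\psi\circ\iota$ with $\psi$ a diffeomorphism of the plane. In particular, the maps $(\theta,l(\theta)x+s(\theta))$ with $l>0$ are realizable.

\emph{Pleats.} Let $\varphi:\R\to\R$ be smooth, with $\varphi(x)=\sin x$ for $x\le0$, $\varphi(x)=x$ for $x\ge1$, and $\varphi'>0$ on $[0,1]$. The entire function $\cosh\sqrt v$ is the limit of the $n$th iterate of $2v^2-1$ evaluated at $1+4^{-n}v/2$, and $\varphi$ is obtained from it by a diffeomorphic change of the variable. Hence $(u,\varphi(v))$ belongs to $\cS$. Let $\Phi(\theta,x)=(\theta,\varphi(x))$. We claim:
\begin{itemize}
\item[$(*)$] on a compact set disjoint from some ray $\{\theta_0\}\times(-\infty,2]$, the map $\Phi$ coincides with $\iota^{-1}G\iota$ for some $G\in\cS$.
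\end{itemize}
Indeed, such a set lies in the union of two $\Phi$-invariant rectangles $[\theta_0+\delta,\theta_0+2\pi-\delta]\times[-r,r]$ and $[\theta_0-\delta,\theta_0+\delta]\times[2,r]$. Embed this annulus in the plane by the identity on the first rectangle, sending the second one to a band in $\{v>1\}$ that passes above the first. This embedding conjugates $\Phi$ to $(u,\varphi(v))$.

Let $h(\theta)=\sin\theta\,\sin(\theta+2\pi/3)$. Take $s=-\pi/2+lh$, with a smooth function $l>0$ such that $s>-3\pi/2$ and $\max s>2$. By $(*)$, the limit $(\theta,\varphi'(s(\theta))x)$ of the maps $(\theta,\epsilon^{-1}[\varphi(s+\epsilon x)-\varphi(s)])$ as $\epsilon\to0$ is realizable. As $\varphi'(s)/h$ is smooth and positive, $(\theta,h(\theta)x)$ is realizable.

\emph{Coverings.} The map $Q(u,v)=(u^2-2,v^2-2)$ belongs to $\cS$, and the ellipse $\gamma(\theta)=(2\cos\theta,2\cos(\theta+2\pi/3))$ satisfies
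$$Q^{2n}(\gamma(\theta))=\gamma(d\theta)\qand\det DQ^{2n}(\gamma(\theta))=d^2\,h(d\theta)/h(\theta).$$
Conjugate by the linear map taking $\iota(\cdot,0)$ to $\gamma$, then by $(\theta,\epsilon x)$, and let $\epsilon\to0$. We find that $(d\theta,\,d\,h(d\theta)x/h(\theta))$ is realizable. By the previous paragraph, so is $(d\theta,h(d\theta)x)$.

\emph{The model.} Take $1\ll K_1\ll K_2$ and define
$$g_0(\theta,x)=\varphi(\Theta),\qquad\Theta=K_1h(\theta)x+3-K_2(1-\cos\theta).$$
Since $\Theta=3$ when $\theta=0$, it follows from $(*)$ that $(d\theta,g_0(d\theta,x))$ is realizable. For $|x|\le4$ we have $\Theta\le3+8K_1^2/K_2$, and so $-1\le g_0<4$. Moreover $\partial_xg_0=K_1h(\theta)\varphi'(\Theta)$, the zeros of $h$ and $\varphi'$ are simple, and $\Theta/K_2$ is $C^2$-close in $\theta$ to the Morse function $\cos\theta-1$. This gives (G$_2$), with a change of sign at $\theta=0$. It also shows that $\{\theta:|\varphi'(\Theta)|<\tau\}$ has measure at most $C\sqrt\tau$, with an absolute constant $C$. So the mean in (G$_3$) is at least $\log K_1-C$. Finally, put $g(\theta,x)=\delta g_0(\theta,x/\delta)$ and $I=[-4\delta,4\delta]$, with $\delta$ small.
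\end{proof}

\section{Lyapunov exponents}\label{se.lyap}
Let $A=\T\times I$ and $V=A\times[-1,1]$. In this section $d$ is large, $F:A\to A$ is $C^4$-close to $F_d$, and $\hat F:V\to V$ is $C^4$-close to $(F,0)$, possibly equal to it. We put $j=\det DF/d$. Notice that $\|D\hat F\|\le2d$.

\subsection{Admissible curves}
Following \cite{V97}, we iterate nearly horizontal curves. A curve in the universal cover of $V$ is \emph{admissible} if it is the graph of a function $(X,Z)$ of $\theta\in\R$ whose components have derivatives of orders one to three bounded by $1$. Its image under $(F_d,0)$ is the graph of $(g(\theta,X(\theta/d)),0)$. So, by (G$_1$), the map $\hat F$ sends admissible curves to admissible curves, and the map $\tau$ induced on the coordinate $\theta$ has $\tau'-d$ and $\tau''$ as small as we wish.

Fix a horizontal curve, and let $\theta_n$ be the coordinate on its $n$th image. We regard $\theta_0\in[0,2\pi]$ as uniformly distributed. Define increasing partitions $\cP_n$ of $[0,2\pi]$, starting from the trivial one, by dividing each atom of $\cP_{n-1}$ into intervals on which $\theta_n$ covers a length between $2\pi$ and $2\pi+O(1/d)$. By bounded distortion, the conditional law of $\theta_n$ on an atom has density as close to uniform as we wish. Let $j_n$ be the value of $j$ at the $(n-1)$th iterate. On an atom of $\cP_n$, and as a function of $\theta_n$, it is $C^3$-close to $\partial_xg(\cdot,x)$ for some $x\in I$. By (G$_2$) and (G$_3$), we can fix $d$ and a $C^4$ neighbourhood $\mathcal F$ of $F_d$ so that, for $F\in\mathcal F$ and $\hat F$ close to $(F,0)$,
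\begin{equation}\label{eq.cond}
\mathbb P(|j_n|<s\mid\cP_n)\le Cs^{1/3},\qquad\E(\log|j_n|\mid\cP_n)>4,
\end{equation}
and $j_n$ takes values above $c$ and below $-c$ on every atom of $\cP_n$.

\begin{lemma}\label{le.lln}
Let $\psi_n$ be random variables with $\|\psi_n-\E(\psi_n\mid\cP_{n+k})\|_2\le Ce^{-ck}$ for all $n,k\ge0$. Then $\frac1N\sum_{n\le N}(\psi_n-\E(\psi_n\mid\cP_n))\to0$ almost surely. In particular, for $0<s<1$, almost surely
\begin{equation}\label{eq.birk}
\liminf\frac1N\sum_{n\le N}\log|j_n|\ge4\qand\limsup\frac1N\sum_{n\le N}\log^+\frac s{|j_n|}\le Cs^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
The centred variable of index $n+k$ is orthogonal to $\cP_{n+k}$-measurable functions. So its covariance with that of index $n$ is $O(e^{-ck})$, and the strong law for variables with summable covariances applies. The logarithms in \eqref{eq.birk} are bounded in $L^4$ by \eqref{eq.cond}. They oscillate by $O(2^{-k/2})$ on those atoms of $\cP_{n+k}$ where $|j_n|\ge2^{-k/2}$, and the other atoms have total measure $O(2^{-k/6})$. So they satisfy the assumption, and \eqref{eq.birk} follows from \eqref{eq.cond}.
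\end{proof}

\subsection{Planar maps}

\begin{proposition}\label{pr.plane}
If $F\in\mathcal F$ is analytic, then $A$ is an expanding trap for $F$.
\end{proposition}

\begin{proof}
Let $\mathcal C=\{j=0\}$. By \cite[Theorem C]{ABV00}, almost every point lies in the basin of an ergodic absolutely continuous invariant probability measure, provided that: $F$ behaves as a power of the distance to $\mathcal C$; the averages of $\log\|DF^{-1}\|$ along almost every orbit have negative upper limit; and the upper averages of $-\log\dist(\cdot,\mathcal C)\,1_{\{\dist(\cdot,\mathcal C)<\delta\}}$ along these orbits tend uniformly to zero with $\delta$. The boundary of $A$ plays no role, since $F(A)\subset\inte A$.

We have $\|DF^{-1}\|\le2/|j|$ and, by {\L}ojasiewicz's inequality, $c\dist(\cdot,\mathcal C)^C\le|j|\le C\dist(\cdot,\mathcal C)$. This gives the first condition. The function in the third condition is at most $2\log^+(C\sqrt\delta/|j|)$. So the other two follow from \eqref{eq.birk} and Fubini's theorem. The second condition also gives the positivity of the exponents.
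\end{proof}

\subsection{Diffeomorphisms}
For a diffeomorphism, an orbit passing near $\{j=0\}$ may turn the second expanding direction into the contracting one. In \cite{BeC14} this is dealt with by taking the expansion $d$ much stronger than the contraction. Here the contraction is much stronger than $d$, and we use analyticity instead.

\begin{proposition}\label{pr.space}
Let $F\in\mathcal F$ be analytic on a complex neighbourhood of $A$, let $\mathcal V$ be a complex neighbourhood of $V$ where $(F,0)$ is defined, and let $K>0$. For every sufficiently small $\epsilon$ the following holds. If $\hat F$ is real, holomorphic on $\mathcal V$, and satisfies there
\begin{equation}\label{eq.flat}
|\hat F-(F,0)|<\epsilon\qand|\det D\hat F|>\epsilon^K,
\end{equation}
then almost every point of $V$ has two positive exponents, and
\begin{equation}\label{eq.wedge}
\liminf\frac1N\Big(\log\|\wedge^2D\hat F^N\|-\sum_{n<N}\log^+\|D\hat F\|\circ\hat F^n\Big)>0.
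\end{equation}
\end{proposition}

\begin{proof}
Constants may depend on $F,\mathcal V,K$, but not on $\epsilon$. Put $L=\log(1/\epsilon)$ and $m=\lceil L\rceil$. By the \emph{frequency} of a set of times we mean its upper density.

For small $r>0$, the admissible curves that extend holomorphically to $|\operatorname{Im}\theta|<r$, with $|X'|,|Z'|\le1$ there, form an invariant class. Indeed, on that strip $|\tau'/d-1|<1/10$, so $\tau$ is injective and its image contains the strip, and the bound on the new slopes persists by continuity. Identify the quotient of $\C^3$ by the tangent of such a curve with the $(x,z)$-plane, with the maximum norm. From time $n-1$ to time $n$, the derivative acts on this quotient by a matrix $A_n$, holomorphic in $\theta_n$ on the strip. Writing $(X,Z)$ for the $n$th curve, its rows are $\partial_{(x,z)}\hat F_2-X'\partial_{(x,z)}\hat F_1$ and $\partial_{(x,z)}\hat F_3-Z'\partial_{(x,z)}\hat F_1$. Since $Z'=O(\epsilon)$,
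$$A_n=\begin{pmatrix}g_n&O(\epsilon)\\O(\epsilon)&O(\epsilon)\end{pmatrix},\qquad g_n=\frac d{\tau'}\,j_n+O(\epsilon),\qquad\det A_n=\frac{\det D\hat F}{\tau'}.$$
In particular $\|A_n\|\le C$, $\|A_n^{-1}\|\le e^{CL}$, and $g_n$ vanishes somewhere on each atom of $\cP_n$. Let $v_0=(1,0)$, $v_n=A_nv_{n-1}=(v_n^x,v_n^z)$ and $s_n=|v^z_n/v^x_n|$.

Call $n$ \emph{critical} if $|j_n|<\sqrt\epsilon$. If $n$ is not critical and $s_{n-1}\le1$, then
\begin{equation}\label{eq.cone}
s_n\le1/3\qand\|v_n\|\ge|j_n|\,\|v_{n-1}\|/3.
\end{equation}
Call $n$ \emph{special} if it is critical or if $s_{n-1}>1/3\ge s_n$. Between two times of the latter kind there is a critical one. So, by \eqref{eq.birk}, special times almost surely have frequency at most $C\epsilon^{1/6}$. Our goal is to bound the frequency of the times with $s_n>1$.

\emph{Step 1: $v_n$ is usually almost constant on small scales.} For $P\in\cP_n$, let $U(P)$ and $U'(P)$ be the complex neighbourhoods of $\theta_n(P)$ of radii $r$ and $r/2$. Let $S_n$ and $S'_n$ be the suprema of $\log\|v_n\|$ on them, seen as $\cP_n$-measurable functions. For an atom $P_1\subset P$ of $\cP_{n+1}$, the set $U(P_1)$ pulls back into $U'(P)$. Hence $S_{n+1}\le S'_n+C$. As $S_0=0$ and $S_N\ge-CLN$, we obtain $\sum_{n<N}(S_n-S'_n)\le CLN$. Thus the times with $S_n-S'_n>L^4$ have frequency at most $CL^{-3}$, at every point.

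Call $n$ \emph{steady} on an atom $P_1\in\cP_{n+m}$ if $\|v_n(\zeta)-v_n(\zeta')\|\le\|v_n(\zeta')\|/10$ for all $\zeta,\zeta'$ in the pull-back of $U(P_1)$ to the $\theta_n$-plane. This pull-back has diameter $O(2^{-m})$. Assume that $S_n-S'_n\le L^4$ on $P$. In one of two fixed orthonormal bases, both components $h$ of $v_n$ satisfy $\sup_{U'}|h|\ge c\sup_{U'}\|v_n\|$. By the Poisson-Jensen formula, for each of them there is a set $\mathcal Z$ of at most $CL^4$ points such that $|h'/h|\le CL^4/\min\{1,\dist(\cdot,\mathcal Z)\}$ on $U'(P)$. So $n$ is steady outside the $CL^42^{-m}$-neighbourhood of these points, which has measure $O(L^82^{-m})$. By Lemma~\ref{le.lln}, the times that are not steady almost surely have frequency at most $CL^{-3}$.

\emph{Step 2: recovery.} Let $E_n$ be the union of the atoms $P\in\cP_{n+m}$ on which $n$ is steady and $s_n>1$ somewhere. For such an atom we have $s_n>1/3$ and $\|v_n\|\le2|v^z_n|$ on all of $U(P)$. Therefore
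$$\Psi=\frac{v^z_{n+m}}{v^z_n}\prod_{i=n+1}^{n+m}\frac{g_i}{\det A_i}-1$$
is holomorphic on $U(P)$ and bounded by $e^{CL^2}$. It equals $-1$ at a zero of $g_{n+m}$ in $P$. By Bernstein's approximation theorem, $\Psi$ is within $1/10$ of a polynomial of degree $CL^2$ on the real interval $\theta_{n+m}(P)$. By Markov's inequality for the derivative of a polynomial, $|\Psi|\ge1/2$ on a subinterval of length $cL^{-4}$.

On the other hand, consider a point of $P$ with no special time in $(n,n+m]$. For all $i$ in this range $s_i>1/3$, and inverting $A_i$ gives
$$v^z_{i-1}\det A_i=g_iv^z_i+O(\epsilon)v^x_i=g_iv^z_i\left(1+O(\sqrt\epsilon)\right).$$
Thus $|\Psi|\le Cm\sqrt\epsilon<1/2$ at that point. We conclude that there is a $\cP_{n+2m}$-measurable set $R_n$, on which some time in $(n,n+m]$ is special, with $\mathbb P(R_n\mid\cP_{n+m})\ge cL^{-4}$ on $E_n$. The events $R_n$ have frequency at most $Cm\epsilon^{1/6}$. By Lemma~\ref{le.lln}, the events $E_n$ almost surely have frequency at most $CL^5\epsilon^{1/6}$.

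\emph{Step 3: conclusion.} By the two steps above, \eqref{eq.cone} applies except at times with frequency $O(L^{-3})$. At each exceptional time $\log\|v_n\|$ drops by at most $CL$. By \eqref{eq.birk},
$$\liminf\frac1N\log\|v_N\|\ge4-\log3-CL^{-2}>\log4.$$
The Jacobian of $D\hat F^N$ on the $(\theta,x)$-plane is at least $c(d/2)^N\|v_N\|$, while $\|D\hat F\|\le2d$. Both conclusions follow from this and Fubini's theorem.
\end{proof}

\begin{remark}\label{re.srb}
Ben Ovadia and Burguet \cite[\S1.2.3]{BB25} proved that, for a $C^\infty$ diffeomorphism of a closed Riemannian three-manifold, almost every point satisfying \eqref{eq.wedge} lies in the basin of a hyperbolic SRB measure with exactly two positive exponents. (Condition \eqref{eq.wedge} implies $\lambda_2>0$ in their notation.) A diffeomorphism of $\R^3$ can be modified outside a ball so as to extend to the sphere. So, if $\hat F$ is the return map of a diffeomorphism to an embedded copy of $V$, Proposition~\ref{pr.space} yields an expanding trap.
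\end{remark}

\section{Return maps}\label{se.return}
Rescalings near a saddle-focus tangency are known in the smooth category \cite{GST08}. We need a version with estimates on complex domains.

\begin{proposition}\label{pr.return}
Let $t_0\in\cT$, with the notation of Subsection~\ref{se.focal}. There are parameters $t_n(a,b)\to t_0$ and local coordinates $\Phi_n$ near $q$, both real analytic in $(a,b)$, such that
$$G_n:=\Phi_n^{-1}\circ f_{t_n}^{k+n}\circ\Phi_n=(M_{a,b}(u,v),0)+O(e^{-cn}),$$
uniformly for $(a,b,u,v,z)$ in any compact subset of $\C^5$. For diffeomorphisms we also have $|\det DG_n|\ge e^{-Cn}$.
\end{proposition}

\begin{proof}
\emph{Passage near $p$.} Let $R_\phi$ denote the rotation by $\phi$, and $\Lambda=\lambda R_\vartheta$. By Poincar\'e's theorem we may assume that $f_t=\Lambda$ on $W^u_{loc}$. Let $B(z)$ be the $w$-derivative of the $w$-component of $f_t$ at $(0,z)$, and let $z_i$ be the orbit of $z$ in $W^s_{loc}$. Since $\Lambda$ is conformal, or nearly so for complex $t$, the products $\Lambda^{-n}B(z_{n-1})\cdots B(z_0)$ converge. Multiplying $w$ by their limit, we obtain coordinates in which $B\equiv\Lambda$. So, on a small complex polydisc,
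$$f_t(w,z)=\left(\Lambda w+O(|z||w|^2),\ z'\right),\qquad|z'|\le\nu_1|z|,$$
for some $\nu_1>0$ with $\nu_1\lambda^2<1$. We may assume that $q$ and $f_{t_0}^k(q)$ lie well inside it. We only use parameters with $|\operatorname{Im}\vartheta|\le C/n$, and write $\lambda$ for $|\lambda(t)|$ in estimates. Summing the errors $\lambda^{n-i}\nu_1^i\lambda^{2(i-n)}$ along an orbit, we get
$$f_t^n(\Lambda^{-n}\xi,z)=\left(\xi+h_n(\xi,z),\ O(\nu_1^n)\right),\qquad h_n=O(\lambda^{-n}),$$
on a fixed polydisc, with the same bounds for the derivatives in $(\xi,z)$. Thus $f_t^{k+n}=(P_n,Q_n)$ near $q$, where $P_n=\Lambda^nW+h_n(\Lambda^nW,Z)$.

\emph{Choice of parameters.} Assume that the kernel of $\partial_wW$ at $(q,t_0)$ is spanned by $(1,0)$, and let $e'$ span its image. Put $e_2=(0,1)$, and define $e_1=(1,*)$ by $\langle\Lambda^{-n}\partial_wP_n\,e_1,e'\rangle=0$. In the basis $(e_1,e_2)$, let $\kappa_1$ be the first coordinate of $\partial_wP_n\,e_2$, and $\kappa_2$ the second coordinate of $\frac12\Lambda^n\partial_w^2W(e_1,e_1)$. Set $\sigma_1=1/(\kappa_1\kappa_2)$ and $\sigma_2=\sigma_1/\kappa_1$. We solve for $(w,z,t)$ the system
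\begin{equation}\label{eq.system}
P_n=w+a\sigma_2e_2,\qquad Q_n=z,\qquad\det\partial_wP_n=0,\qquad\tr\partial_wP_n=b.
\end{equation}
Let $D=\det\partial_wW$. By (F$_1$) and (F$_2$), the functions $(W,D,z,\vartheta)$ are local coordinates near $(q,t_0)$. Write $\vartheta=(2\pi m_n+\phi)/n$, with integers $m_n$ such that $2\pi m_n/n\to\vartheta(t_0)$, and $W=\Lambda^{-n}\xi$. The $t$-derivative of $\Lambda^{-n}$ tends to zero, so we may use $(\xi,D,z,\phi)$ as unknowns. After division of the last two equations by $\lambda(t)^{2n}$ and $\lambda(t)^n$, the system converges uniformly on a complex domain to
$$\xi=w,\qquad z=0,\qquad D=0,\qquad\tr(R_\phi\partial_wW)=0,$$
where $w$ and $\partial_wW$ now depend only on $(D,z)$. This limit has a nondegenerate real solution, with $R_\phi e'$ parallel to $(1,0)$. Near it $|\kappa_1|$ and $|\kappa_2|$ have order $\lambda^n$, the latter because $\partial_w^2W(e_1,e_1)$ is transverse to $e'$. So $\sigma_1$ and $\sigma_2$ are well defined, with orders $\lambda^{-2n}$ and $\lambda^{-3n}$. By the implicit function theorem, \eqref{eq.system} has a solution $(w_*,z_*,t_n)$ tending to $(q,t_0)$, which is holomorphic in $(a,b)$ and real for real $(a,b)$.

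\emph{Rescaling.} Let $\delta_n=e^{-cn}$, with $c$ so small that $e^{-2c}>\nu_1\lambda^2$ and $e^{-c}>\lambda^{-1}$, and define
$$\Phi_n(u,v,z)=\left(w_*+\sigma_1ue_1+\sigma_2ve_2,\ z_*+\delta_n\sigma_1^2z\right).$$
By \eqref{eq.system}, at the centre $\partial_wP_n\,e_1=0$ and $\partial_wP_n\,e_2=\kappa_1e_1+be_2$. The first identity gives $\partial_wWe_1=O(\lambda^{-n})$. So, for bounded $(u,v,z)$, the functions $\Lambda^nW$ and $Z$ vary by $O(\lambda^{-2n})$, and differ from their linearizations in $(u,v)$ by $O(\lambda^{-3n})$. Hence $h_n(\Lambda^nW,Z)$ differs from its linearization by $O(\lambda^{-4n})$. Taylor's formula for $W$ now yields
$$P_n\circ\Phi_n=w_*+\left(\sigma_1v+O(\lambda^{-3n})\right)e_1+\left(\sigma_2(a+bv+u^2)+O(\delta_n\lambda^{-3n})\right)e_2.$$
Moreover $Q_n\circ\Phi_n=z_*+O(\nu_1^n\lambda^{-2n})=z_*+O(\delta_n^2\lambda^{-4n})$. This is the first conclusion. The second holds because $\Phi_n$ is affine in a fixed chart, and $|\det Df_t|$ is bounded below along the orbits involved.
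\end{proof}

\section{Persistence of tangencies}\label{se.persist}

\begin{proposition}\label{pr.persist}
Every point $(\alpha_0,\beta_0)$ with $0<|\beta_0|\le\alpha_0/4$ has an open neighbourhood $\mathcal B$ with the following property. Let $k$ be large and $\mathcal B_k=(-2,0)+4^{-k}\mathcal B$. If an analytic family is, in some $C^4$ coordinates and parameters, sufficiently $C^4$-close to $(M_{a,b},0)$ on $\mathcal B_k\times[-4,4]^2\times[-1,1]$, then nondegenerate focal tangencies are dense in $\mathcal B_k$.
\end{proposition}

The closeness required depends on $k$. We first deal with $M=M_{a,b}$ itself, where $(a,b)=(-2+4^{-k}\alpha,4^{-k}\beta)$ and $(\alpha,\beta)\in\mathcal B$. Constants do not depend on $k$.

\subsection{A non-recurrent critical orbit}
Let $(u_n,v_n)$ be the orbit under $M^2$ of a point $(0,v_0)$ of the critical line. Write
$$v_n=2\cos\theta_n,\qquad u_1=-2\cos\omega_1,\qquad u_n=2\cos\omega_n\quad(n\ge2).$$
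Here $\omega_1>0$ is small, and each later angle is the determination closest to twice the previous one.

\begin{lemma}\label{le.survive}
For large $k$ and every $(\alpha,\beta)\in\mathcal B$ there is $v_0$ such that $|\sin2\theta_n|\ge c$ for all $n\ge0$, and $|\sin2\omega_n|\ge c\min\{1,2^{n-k}\}$ for all $n\ge1$.
\end{lemma}

As in the gap lemma \cite{N79} and in blenders \cite{BD96}, we select nested arcs. The difficulty is that $M^2$ is almost conformal in these angles and has no invariant cone. So the slope of the arcs has to be steered by the selection itself.

\begin{proof}
\emph{Constants.} By the equivalence of the $L^2$ and $L^4$ norms of lacunary sums and the Paley-Zygmund inequality \cite[Chapter V]{Z59}, there is an absolute $c_0>0$ such that every finite real sum $S=\sum c_i\sin2^i\theta$ satisfies
\begin{equation}\label{eq.pz}
S\ge c_0\Big(\sum c_i^2\Big)^{1/2}
\end{equation}
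on a proportion at least $c_0$ of a period. Here we use that $S$ is odd. Fix $\ell=2\pi2^{-N_0}$ much smaller than $c_0$. Then fix $N\gg N_0$, then a multiple $n_0\gg N$ of $N$, and finally let $k$ be large.

Let $\xi_n(\theta)=\sum_{i<n}\varpi_i(\alpha+2\beta\cos2^i\theta)$. These functions decrease, and converge in $C^1$, to a nonconstant function $\xi$ with positive mean. Also $\xi_n''=O(n)$. Taking $\mathcal B$ small, fix an interval $J$ and $m_0\in\Z$ such that $\xi>c$ and $1.4<2^{m_0-1}|(\sqrt\xi)'|<3$ on $J$. Put
$$m=k+m_0,\qquad\Omega_n=2^m\omega_n,\qquad\varepsilon_n=2^{-k}/|\sin2\omega_n|.$$
The number $\Omega_n$ is a forecast of $\omega_{n+m}$. Call $i$ \emph{marked} if $i=n_0$, or if $i>n_0$ and $i+m\equiv N_0\pmod N$. For $n=n_0,n_0+N,\dots$ we construct nested compact arcs $J_n$ of the critical line on which:
\begin{itemize}
\item[(a)] $\theta_n$ is a coordinate covering an interval of length $\ell$, and the slope $\varrho_n=d\Omega_n/d\theta_n$ satisfies $1\le|\varrho_n|\le4$ and $|d\varrho_n/d\theta_n|\le1$;
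\item[(b)] $|\sin\theta_n|\ge\ell$, and $|\sin\Omega_i|\ge\ell^2$ for all marked $i\le n$.
\end{itemize}
For fixed $n$ and $k\to\infty$, the recurrence gives $\theta_n\to2^n\theta_0$ and $4^{k+1-n}\omega_n^2\to\xi_n(\theta_0)$ in $C^2$, wherever $\sin2^n\theta_0\ne0$. Since $2^{n_0}|J|$ is large and $\ell$ is small, we find $J_{n_0}$ with $\theta_0\in J$ and $1.3<|\varrho_{n_0}|<3.1$.

\emph{One step.} As long as $\varepsilon_n$ is small and $|\sin2\theta_n|$ is bounded below,
\begin{equation}\label{eq.step}
\theta_{n+1}=2\theta_n+O(4^{-k}),\qquad\Omega_{n+1}=2\Omega_n-2^{m-2k}\,\frac{\alpha+2\beta\cos\theta_n}{2\sin2\omega_n}+O(\varepsilon_n^2).
\end{equation}
The errors are bounded together with two derivatives in $(\Omega_n,\theta_n)$. Hence
\begin{equation}\label{eq.slope}
\varrho_{n+1}=\varrho_n+2^{m-2k}\,\frac{\beta\sin\theta_n}{2\sin2\omega_n}+O(\varepsilon_n^2+4^{-k}),
\end{equation}
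and $d\varrho_n/d\theta_n$ is halved at each step, up to $O(\varepsilon_n)$.

We claim that (b) implies
\begin{equation}\label{eq.eps}
\varepsilon_l\le C2^{-l}+C'2^{-k}\qquad\text{for }n_0\le l\le n+N,
\end{equation}
with $C$ independent of $n_0$. Assume this for the times before $l$. Then \eqref{eq.step} gives $|2^{i-l}\Omega_l-\Omega_i|\le\ell^2/2$ for $n_0\le i\le l$. With $i=n_0$, this shows that $\omega_l$ has order $2^{l-k}$, which proves \eqref{eq.eps} if $l\le k-C$. Otherwise, let $i$ be the least marked time with $i+m>l$. Then $i\le\min\{l,n\}$, the number $i+m-l$ is bounded, and by (b)
\begin{equation}\label{eq.fore}
|\sin(2^{i+m-l}\omega_l)|\ge\ell^2/2.
\end{equation}
Since $|\sin x|\ge|\sin2x|/2$, the claim follows. The same inequality shows that a lower bound for $|\sin2^N\theta_n|$ gives one for $|\sin2\theta_l|$, $n\le l<n+N$.

\emph{Selection.} Given $J_n$, let $i$ be the marked time in $(n,n+N]$. Discard the points of $J_n$ where $\theta_n$ is within $2^{-N}\ell$ of an endpoint, and those where
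$$|\sin2^N\theta_n|<2\ell\qquad\text{or}\qquad|\sin2^{i-n}\Omega_n|<2\ell^2+4\ell\,2^{i-n-N}.$$
By (a), they form a proportion at most $C(\ell+2^{-N})<c_0$ of the interval $\theta_n(J_n)$, with an absolute constant $C$. Let $J_{n+N}$ be the arc on which $\theta_{n+N}$ covers an interval of length $\ell$ centred at one of the remaining points. It satisfies (b) and the bound on $d\varrho/d\theta$. While $n\le3k$ any choice will do, since by \eqref{eq.slope} and \eqref{eq.eps} the total change of the slope is at most $C2^{-n_0}+C'k2^{-k}$.

For $n>3k$, the angle $\omega_n$ varies by $O(2^{-k})$ on $J_n$. Let $c_l=1/\sin2^{l+1}\omega_n$, evaluated at one point of $J_n$. By \eqref{eq.slope}, on $J_{n+N}$,
$$\varrho_{n+N}-\varrho_n=2^{m-2k-1}\beta\Big(\sum_{l<N_0}c_l\sin2^l\theta_n+\sum_{N_0\le l<N}c_l\sin2^l\theta_n+o(1)\Big).$$
By \eqref{eq.fore} we have $|\sin2^{N_0}\omega_n|\ge\ell^2/2$. So the first sum is bounded in terms of $\ell$ only. The second sum has period $\ell$, and its coefficients have Euclidean norm $\Sigma\ge\sqrt{N-N_0}$. It varies by at most $2\ell\Sigma$ on $J_{n+N}$. By \eqref{eq.pz}, we can choose the centre of $J_{n+N}$ so that the whole bracket has a prescribed sign on $J_{n+N}$, and modulus at least $1$. Now, by (a), either $|\varrho_n|\le3$ on all of $J_n$ or $|\varrho_n|\ge2$ on all of $J_n$. We make $|\varrho|$ increase in the first case and decrease in the second. The change is $O(2^{-k})$, so (a) persists.

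By (b) and \eqref{eq.eps}, a point common to all the arcs has the required properties.
\end{proof}

\subsection{Unfolding}\label{se.unfold}
The map $M$ has a fixed focus $p=(y_*,y_*)$ near $(-1,-1)$, with
\begin{equation}\label{eq.angle}
\cos\vartheta=\frac b{2\sqrt{-2y_*}}.
\end{equation}
As $k\to\infty$, we have $\partial_a\vartheta\to0$ and $\partial_b\vartheta\to-1/\sqrt8$. The critical point $q=(0,v_0)$ of Lemma~\ref{le.survive} has a backward orbit which avoids the critical line and converges to $p$. It is obtained by always taking the negative square root.

We have $2u_n=\pm2\sin2\omega_n/\sin\omega_n$ and $\sin\omega_{n+1}=(1+O(\varepsilon_n^2))\sin2\omega_n$, and similarly for $v_n$. So any product of $l$ consecutive factors $|2u_n|$, $n\ge1$, or $|2v_n|$, is at least $c(1.9)^l$. As $b$ is small, $M$ is uniformly expanding along the orbit of $M(q)$, uniformly in $k$. The inverse branches along this orbit are therefore defined, and contract exponentially, on balls of a fixed radius and for all parameters $t$ near the given one. They define a continuation $x(t)$ of $M(q)$.

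Each of these balls contains a \emph{regular} preimage of $p$ of bounded order, meaning one whose orbit avoids the critical line. Indeed, for $M_{-2,0}$ the points with both angles in $\D$ are regular preimages and are dense in $[-2,2]^2$, and we only need finitely many of them. Pulling back, we get regular preimages $x_n(t)$ of $p$ that converge to $x(t)$ in $C^1$.

The critical values of $M$ form the line $v-a-bu=0$. Let $\mu(t)$ and $\mu_n(t)$ be the values of $v-a-bu$ at $x(t)$ and $x_n(t)$. The velocity of the orbit of $x(t)$ is the unique bounded solution of the differentiated recurrence. It is bounded uniformly in $k$, and
$$\dot u_1=-\sum_{i\ge1}\frac{\dot a+\dot b\,v_i+b\,\dot v_i}{\prod_{r=1}^i2u_r}.$$
Hence $\partial_b\mu$ is bounded and $\partial_a\mu\to\frac13-1$. So $d\mu$ and $d\vartheta$ are independent for large $k$. As $\mu$ vanishes at the given parameter, the functions $\mu_n$ have zeros converging to it. Each of them is a focal tangency, because the corresponding homoclinic orbit meets the critical line exactly once. It is nondegenerate, because its splitting function is $\mu_n$ times a nonvanishing factor. This proves Proposition~\ref{pr.persist} for $M$.

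\subsection{Nearby families}
Let $f=(f_1,f_2)$ be $C^4$-close to $(M,0)$, with $k$ fixed. Let $\eta$ be a smooth function supported in $(-4,4)^2\setminus\{u=0\}$. We take it equal to $1$ on a neighbourhood of $\{|u|\ge c\}\cap[-3,3]^2$, with $c$ so small that this set contains all the regular orbits used above. For functions $e$ of $(t,w,z)$ with values in $\R^2$ and supported where $\eta$ is, consider the equation
$$e=\eta\cdot\left(\partial_wf_1-(e\circ f)\,\partial_wf_2\right)^{-1}\left((e\circ f)\,\partial_zf_2-\partial_zf_1\right).$$
The functions $\partial_zf_1$, $\partial_wf_2$ and $\partial_zf_2$ are $C^3$-small. So the right hand side is a contraction of a small ball in $C^3$, and there is a $C^3$-small solution. The foliation tangent to $(e,1)$ is invariant under $f$ wherever $\eta=1$. Let $\pi$ be the projection onto $\{z=0\}$ along it. In that region $\pi\circ f=\bar f\circ\pi$, for a planar family $\bar f$ which is $C^3$-close to $M$.

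The unstable manifold of the continuation of $p$ contains a $C^3$-small graph over a neighbourhood of the arc $J_{n_0}$. The restriction of $\pi\circ f$ to this graph is a fold, and its curve of critical values is $C^2$-close to that of $M$, parameters included. A regular $\bar f$-preimage of $\pi(p)$ on this curve gives a focal tangency of $f$. The proof of Lemma~\ref{le.survive} only uses the initial arc, up to $C^2$-small errors, and the estimates \eqref{eq.step}. Both persist. The derivatives of $\mu$ and $\vartheta$ in Subsection~\ref{se.unfold} also change little, by uniform expansion. This completes the proof of Proposition~\ref{pr.persist}.

\section{Newhouse sets}\label{se.proofs}

\subsection{General families}

\begin{proof}[Proof of Theorem~\ref{th.persist}]
Let $t_0\in\cT$ and fix a set $\mathcal B_k$ as in Proposition~\ref{pr.persist}. For large $n$, that proposition applies to the family $G_n$ of Proposition~\ref{pr.return}. So there is a dense set of $(a,b)\in\mathcal B_k$ with a focal tangency for which $(\mu,\vartheta)\circ t_n$ has rank two. At these points $t_n$ is a local diffeomorphism and $t_n(a,b)\in\cT$. Hence $t_n(\mathcal B_k)$ meets $\cN$, and these sets converge to $t_0$.
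\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.attr}]
By Propositions~\ref{pr.univ} and~\ref{pr.model}, there are $(a,b)$, an integer $l$ and an affine map $\psi$ such that $F=(\psi\iota)^{-1}M_{a,b}^l(\psi\iota)$ belongs to $\mathcal F$. This map is analytic. Given $t_0\in\cT$, write the iterate $G_n^l$ in the same coordinates. It is $O(e^{-cn})$-close to $(F,0)$ on a fixed complex neighbourhood of $V$, and for diffeomorphisms its Jacobian is at least $e^{-Cn}$. So, for large $n$, either Proposition~\ref{pr.plane}, or Proposition~\ref{pr.space} with Remark~\ref{re.srb}, gives an expanding trap for $f_{t_n}$. The assumptions of those propositions persist for nearby parameters, after shrinking the complex neighbourhood. Below we consider only traps of this kind.

Such a trap contains no periodic point whose two largest eigenvalues have the same modulus. Indeed, $\|D\hat F^i\|\ge(d/2)^i$, whereas $\|\wedge^2D\hat F\|\le Cd$ with $C$ independent of $d$.

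Let $\mathcal W_r\subset\cN$ be the open set of parameters with $r$ pairwise disjoint traps, and assume by induction that it is dense in $\cN$. Take $t_0\in\cT\cap\mathcal W_r$. For $t$ near $t_0$, the $r$ traps avoid a fixed neighbourhood of the focus $p$. For large $n$, every orbit in the new trap of $f_{t_n}$ visits this neighbourhood. As traps are forward invariant, the new one is disjoint from the others. Hence $t_0\in\overline{\mathcal W_{r+1}}$, and $\mathcal W_{r+1}$ is dense in $\cN$. The last assertion follows from Baire's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.univ}]
Let $\mathcal O\subset C^\infty(\R^2,\R^2)$ be an open set that meets $\cS$. The set of $t$ such that $f_t$ has a renormalization in $\mathcal O$ is open. It accumulates on every point of $\cT$, by Propositions~\ref{pr.univ} and~\ref{pr.return} and because an embedding of a closed disc extends to a diffeomorphism of the plane. So it is dense in $\cN$. It remains to let $\mathcal O$ run over a countable base.
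\end{proof}

\subsection{Quadratic maps}

\begin{proof}[Proof of Theorem~\ref{th.mira}]
The compact set $\{1\le\alpha\le4,\ \kappa\alpha\le|\beta|\le\alpha/4\}$ is covered by finitely many neighbourhoods $\mathcal B$ from Proposition~\ref{pr.persist}. For small $\epsilon$, the corresponding sets $\mathcal B_k$ with $k$ large cover $\Sigma_\kappa$. So $\Sigma_\kappa\subset\cN$.

Now let $(a,b)=(-4,-2)$. By \cite{PT06}, on the curvilinear triangle $\{|u|\le4,\ 2|u|-4\le v\le u^2/4\}$ the map $M$ is conjugate to the two-dimensional tent map, which sends each half of a triangle onto the whole by an expanding similarity. The critical segment is mapped into the boundary, which is invariant. Hence the preimages of the interior focus $p=(-1,-1)$ are regular and dense in the triangle. For the same reason, the interior critical point $q=(0,-1)$ has a backward orbit which avoids the critical line and converges to $p$.

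The point $M^2(q)=(-2,1)$ has period two, with multipliers $4$ and $-2$. Its continuation $(P,Q)$ satisfies $P+Q=1+b$ and $P=P^2+a+bQ$, and the continuation of $M(q)$ is $(-Q,P)$. Thus, in the notation of Subsection~\ref{se.unfold},
$$\mu=P^2+2b(1+b-P),\qquad d\mu=2(P-b)\,dP+2(Q+b)\,db=-2\,db.$$
On the other hand $\partial_ay_*=1/5$, and so $\partial_a\vartheta\ne0$ by \eqref{eq.angle}. As in that subsection, $(-4,-2)\in\overline\cT$. We conclude by Theorem~\ref{th.persist}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.henon}]
Dividing $z$ by a large constant makes $H_{a,b,0}$ as close as we wish to $(M_{a,b},0)$. Cover $\Delta$ by finitely many sets $\mathcal B_k$ and apply Proposition~\ref{pr.persist}, whose proof is local in the parameter.
\end{proof}

\begin{remark}\label{re.tent}
The tangencies found in $\Sigma_\kappa$ belong to the fixed focus $p$, and the sinks given by Proposition~\ref{pr.return} with $(a,b)=(0,0)$ lie in $W^u(p)$. Hence, for an open and dense set of parameters in $\Sigma_\kappa$, no transitive attractor of $T_{a,b}$ contains $p$ in its interior. Near $(-4,-2)$, the traps of Theorem~\ref{th.attr} have arbitrarily large periods, while their return maps have derivative bounded by $2d$. So there are parameters arbitrarily close to $(-4,-2)$ with infinitely many ergodic absolutely continuous invariant probability measures, some of them with arbitrarily small entropy. By contrast, the tent map conjugate to $T_{-4,-2}$ has entropy $\log2$, and within the family of tent maps this entropy is continuous \cite{AP21}.
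\end{remark}

\end{document}
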